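\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,anysize,hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\tO}{\widetilde{\mathcal{O}}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ord}{\mathrm{Ord}}
\newcommand{\pos}{\mathrm{pos}}
\newcommand{\Std}{\mathrm{Std}}
\newcommand{\Quot}{\mathrm{Quot}}
\newcommand{\area}{\mathrm{area}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

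\title{Cell decompositions for all plane curve singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\keywords{Compactified Jacobians, affine Springer fibers, cell decompositions, Dyck paths}
\subjclass{14H20, 14H40, 14M15, 05E14}

\begin{abstract}
We decompose the compactified Jacobian of an arbitrary irreducible plane curve singularity into cells $(\C^*)^a\times\C^b$, and show that it is piecewise isomorphic to a union of affine spaces labeled by nested Dyck paths. We also construct such cells for the Quot schemes of the normalization of any reduced plane curve singularity, in any rank, and for all affine Springer fibers of semisimple elements for $\GL_N$.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about cutting compactified Jacobians of plane curve singularities into simple pieces. We put no restriction on the Puiseux exponents, and in most statements the curve may have several branches. In the introduction the ground field is $\C$. The constructions work over other fields as well, see Section \ref{sec: background}.

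There are two main reasons to want explicit decompositions of these spaces. Compactified Jacobians are affine Springer fibers for $\GL_N$ \cite{Laumon}, so their point counts are orbital integrals. They are also tied to the homology and the superpolynomials of algebraic knots by the conjectures of \cite{ORS,CheD,CheP,KivTrinh}.

So far cells have been found only for special curves. Lusztig and Smelt \cite{LS} paved the compactified Jacobian of $x^m=y^n$ by affine spaces, and Goresky, Kottwitz and MacPherson \cite{GKM} treated all equivalued affine Springer fibers. Piontkowski \cite{Piont} handled one Puiseux pair and a few families with two pairs. Gorsky, Mazin and Oblomkov \cite{GMO} paved the compactified Jacobians of \emph{generic} curves, with Puiseux exponents $(nd,md,md+1)$, and labeled the cells by Dyck paths. Related decompositions for generic and quasi-homogeneous curves appear in \cite{DengSu,HJO}. The cells in \cite{Piont,GMO} are intersections with Schubert cells. In general these intersections are not affine spaces, and they can be reducible already for $(t^6,t^9+t^{13})$ \cite{CheP}. The cases of more Puiseux pairs and of flags of modules were posed as problems in \cite{GMO}.

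For arbitrary branches, the known results are numerical. Kivinen and Tsai \cite{KivTsai} expressed the number of points over a finite field as a sum over \emph{nested Dyck paths}, which for two Puiseux pairs are the cabled Dyck paths of \cite{GMO}. Recently Oblomkov \cite{Obl} proved that the class in the Grothendieck ring of varieties is a polynomial in $\LL=[\A^1]$, and computed it by elliptic Hall operators. His recursion isolates certain classes by subtraction, so it does not produce a decomposition.

Our main theorem provides cells for every branch. As in \cite{Deodhar,Mellit}, a \emph{cell} is a variety $(\C^*)^a\times\C^b$. A \emph{cell decomposition} is a finite filtration by closed subvarieties whose successive differences are cells.

\begin{theorem}
\label{thm: intro main}
Let $C$ be an arbitrary irreducible plane curve singularity with delta invariant $\delta$. Then:

a) The compactified Jacobian $\overline{JC}$ admits a cell decomposition.

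b) The decomposition can be chosen so that the number of cells $(\C^*)^a\times\C^b$ depends only on $a$, $b$ and the Puiseux exponents of $C$.

c) The number of cells with $a=0$ equals the number of nested Dyck paths $\Pi$ of $C$. Moreover, $\overline{JC}$ is piecewise isomorphic to
$$
\bigsqcup_{\Pi}\ \A^{\delta-\area(\Pi)}.
$$
\end{theorem}

Here two varieties are piecewise isomorphic if they can be cut into finitely many locally closed pieces that are isomorphic in pairs. Nested Dyck paths are recalled in Section \ref{sec: dyck}. Part (c) uses the point count of \cite{KivTsai}, while (a) and (b) are independent of it.

We deduce Theorem \ref{thm: intro main} from a statement about all reduced curves and modules of all ranks. Let $(R,\fm)$ be the complete local ring of a reduced plane curve singularity, with normalization $\tO=\prod_b\C[[t_b]]$. Choose a rank $r_b\ge1$ for each branch $b$ and put $\Lambda=\bigoplus_b\C[[t_b]]^{r_b}$. Let $\Quot^l_R(\Lambda)$ be the variety of $R$-submodules $L\subset\Lambda$ of colength $l$. Let $\Std^l_R(\Lambda)$ be its open subset of \emph{standard} modules, defined by $\tO L=\Lambda$.

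\begin{theorem}
\label{thm: intro quot}
For all $R$, $\Lambda$ and $l$ the following holds:

a) The varieties $\Std^l_R(\Lambda)$ and $\Quot^l_R(\Lambda)$ admit cell decompositions such that the number of generators $\rho(L)=\dim L/\fm L$ is constant on each cell.

b) The number of cells with given $a$, $b$ and $\rho$ depends only on $l$, the ranks, and the equisingularity type of $R$.

c) Cell decompositions, with numbers of cells depending only on the discrete data, also exist for the varieties of pairs $\fm L\subset L'\subset L$ and of flags of $R$-modules $L=L_0\supset\dots\supset L_p=xL$. Here $L$ runs over $\Std^l_R(\Lambda)$ or $\Quot^l_R(\Lambda)$, the dimensions of the quotients are fixed, and $x$ is a coordinate transversal to all branches.
\end{theorem}

For a branch and $\Lambda=\tO^r$, the motivic superpolynomial of Cherednik and Philipp \cite{CheP,CheP2} can be written as
$$
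\mathcal{H}^{\mathrm{mot}}=\sum_{l,\rho}\ \bigl[\{L\in\Std_R^l(\tO^r):\rho(L)=\rho\}\bigr]\ T^l\prod_{i=r}^{\rho-1}(1+\mathbf{a}\,\LL^i).
$$
Its polynomiality in $\LL$ and its topological invariance are due to Oblomkov, who identified it with an iterated elliptic Hall algebra expression \cite[Theorems 1.1 and 1.3]{Obl}. Theorem \ref{thm: intro quot}(a) immediately adds a positivity statement.

\begin{corollary}
\label{cor: intro positive}
For every branch and every rank, $\mathcal{H}^{\mathrm{mot}}$ is a polynomial in $\LL-1$, $T$ and $\mathbf{a}$ with nonnegative integer coefficients.
\end{corollary}

This is a weak form of the positivity in $\LL,T,\mathbf{a}$ conjectured for superpolynomials in \cite{CheD}.

Next, we turn to loop groups. Let $F=\C((x))$, let $P\subset\GL_N(F)$ be a parahoric subgroup, and let $PwP$ be a double coset.

\begin{theorem}
\label{thm: intro springer}
Let $X$ be either the affine Springer fiber $\{gP: g^{-1}\gamma g\in\mathrm{Lie}\,P\}$ of a semisimple $\gamma\in\mathfrak{gl}_N(F)$, or the affine Lusztig variety $\{gP: g^{-1}\gamma g\in PwP\}$ of a semisimple $\gamma\in\GL_N(F)$. Then:

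a) $X$ is an increasing union of closed subvarieties which admit cell decompositions.

b) If $\gamma$ is regular, then every irreducible component of $X$ is rational.
\end{theorem}

This does not extend to all groups: Bernstein and Kazhdan found a nonrational component for $\mathrm{Sp}_6$ \cite[Appendix]{KL}. Cells also control algebraic cycles, which is not possible from the class in the Grothendieck ring alone.

\begin{corollary}
\label{cor: intro chow}
Let $X$ be one of the varieties in Theorems \ref{thm: intro main} and \ref{thm: intro quot}. The Chow groups of $X$ are generated by the closures of the cells, and the cycle map $\mathrm{CH}_i(X)\otimes\Q\to W_{-2i}H^{BM}_{2i}(X,\Q)$ is an isomorphism.
\end{corollary}

\subsection{Proof strategy and organization of the paper}

We never compare a module with a fixed flag, so Schubert strata and semigroup modules play no role. Instead we compare a chain of lattices with its own translate. Let $x,y$ be coordinates on the curve. We study the varieties of chains $L=(L_i)$, periodic under $x$, for which the relative position of $L$ and $yL$ is prescribed. These are affine Lusztig varieties, and we prove by induction on blow-ups that all of them have cell decompositions.

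The basic step is an {\bf elementary move}, which replaces a part of $L$ by the flag that a translate $gL$ induces on it. The fibers of a move are intersections of two Schubert strata, and these have cell decompositions of Deodhar type. Section \ref{sec: background} recalls this fact in the form we need. In Section \ref{sec: moves} we use it to perform four operations:
\begin{itemize}
\item replace $L_0$ by $L_0+zL_0$, where $z=y/x$;
\item separate the branches with different tangent directions;
\item replace $z$ by $z-c$;
\item exchange the roles of $x$ and $y$.
\end{itemize}
None of them requires subtracting or dividing classes of varieties. In Section \ref{sec: induction} we show that together they carry out one blow-up of the curve, and prove Theorem \ref{thm: intro quot}. The remaining results are derived in Section \ref{sec: applications}.

\begin{remark}
Several ingredients come from earlier work. The elementary move is a variant of the reduction method of Deligne and Lusztig \cite{DL} and of B\'edard's refinement of flags \cite{Bedard}. He \cite{He} applied Deligne--Lusztig reduction to affine Lusztig varieties, and used it to reduce them to affine Springer fibers. Geometric recursions for affine Springer fibers were found by Tsai \cite{Tsai} and Oblomkov \cite{Obl}, and the latter also uses blow-ups, chains and Krylov flags. The new point is that the last two operations above turn the Springer fiber of the blown-up curve into affine Lusztig varieties again. Hence the reduction can be continued until the curve is resolved.
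\end{remark}

\subsection{Beyond cell decompositions}

We do not claim that the torus factors can be removed, so our results do not give purity or the Betti numbers. In Theorem \ref{thm: intro quot} tori are necessary already for the node (Example \ref{ex: node}). There is a reason to expect them for branches too. Su \cite{Su} found odd classes in the bottom row of the Khovanov--Rozansky homology of the branch $(t^{32},t^{56}+t^{115})$. If this row matches $H^*(\overline{JC})$ together with its parity, then that compactified Jacobian has no affine paving.

We also do not treat the Hilbert schemes of points $\Quot^l_R(R)$. Our induction uses that $\Lambda$ is a module over the blown-up curve, which fails for $R$ itself.

\section{Background}
\label{sec: background}

From now on $k$ is a perfect field. A variety is a reduced separated $k$-scheme of finite type. All subschemes and fiber products are taken with the reduced structure, and we describe them by their geometric points.

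\subsection{Cell decompositions}

\begin{definition}
A {\bf filtered partition} of a variety $X$ is a partition into locally closed subvarieties $X_1,\dots,X_m$ such that all unions $X_1\cup\dots\cup X_i$ are closed. It is a {\bf cell decomposition} if $X_i\simeq\Gm^{a_i}\times\A^{b_i}$ for all $i$. The {\bf type} of a cell decomposition is the polynomial $\sum_iu^{a_i}v^{b_i}$.
\end{definition}

The empty variety has a cell decomposition of type $0$. The preimage of a filtered partition under a morphism is filtered. If each piece of a filtered partition is given a filtered partition, then the resulting partition of $X$ is filtered. So cell decompositions of the pieces combine to a cell decomposition of $X$, and the types add. Under products the types multiply.

A variety with a cell decomposition of type $P$ has class $P(\LL-1,\LL)$. Over $\mathbb{F}_q$ it has $P(q-1,q)$ points.

\begin{lemma}
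\label{lem: piecewise}
Suppose that $X$ and $X'$ have cell decompositions of types $P$ and $P'$, and that $P(q-1,q)=P'(q-1,q)$ in $\Z[q]$. Then $X$ and $X'$ are piecewise isomorphic.
\end{lemma}

\begin{proof}
Cut each factor $\A^1$ into $\Gm$ and a point. Then $X$ is cut into tori, and the number of tori of dimension $a$ is the coefficient of $u^a$ in $P(u,u+1)$. The same holds for $X'$.
\end{proof}

\subsection{Curves and blow-ups}
\label{sec: curves}

A \emph{germ} is a reduced one-dimensional ring $R=k[[X,Y]]/(f)$ whose normalization has the form $\tO=\prod_bk[[t_b]]$. We always assume that $k$ has more elements than $R$ has branches. We write $\fm$ for the maximal ideal, $\Ord_b$ for the order in $t_b$, and $\delta(R)=\dim\tO/R$.

By \emph{coordinates} we mean a pair $(x,y)$ of generators of $\fm$, each of them nonzero on every branch. The multiplicity of a branch $b$ is $\min(\Ord_bx,\Ord_by)$, and the multiplicity $n$ of $R$ is the sum of these numbers. An element of $\fm$ is \emph{transversal} if its order on each branch equals the multiplicity of that branch. Among the linear combinations of two generators of $\fm$, each branch excludes one line. So by our assumption on $k$ there are coordinates with both $x$ and $y$ transversal.

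Let $(x,y)$ be any coordinates and $z=y/x$. On each branch, $z$ takes a value in $k\cup\{\infty\}$ at $t_b=0$. For each value $c$ that occurs, let $\tO_c$ be the product of the corresponding factors of $\tO$. Let $R_c\subset\tO_c$ be the closed subalgebra generated by $x$ and $z-c$ if $c\neq\infty$, and by $z^{-1}$ and $y$ if $c=\infty$. Each $R_c$ is a germ, and the blow-up of $R$ at $\fm$ is
$$
R'=\prod_cR_c.
$$

\begin{lemma}
\label{lem: blowup}
We have $R'\fm^n=\fm^n$. If $R$ is singular then $\delta(R_c)<\delta(R)$ for all $c$.
\end{lemma}

\begin{proof}
Choose coordinates $(w,w')$ with $w$ transversal, so that $R'=k[[w]][w'/w]$ and $\fm R'=wR'$. The element $w'/w\in\tO$ satisfies its characteristic polynomial over $k[[w]]$, which is monic of degree $n$. Hence $\fm^nR'=w^nR'$ is spanned over $k[[w]]$ by the elements $w^{n-i}(w')^i$ with $i<n$, and these lie in $\fm^n$. If $R$ is singular then $\fm$ is not principal, so $R'\ne R$ and $\sum_c\delta(R_c)<\delta(R)$.
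\end{proof}

Equisingularity is defined by induction on $\delta$. Any two smooth germs are equisingular. In general, an equisingularity is a bijection between the branches which preserves their multiplicities and their grouping into the germs $R_c$, and which induces equisingularities between these germs. The two germs may be defined over different fields. Complex branches are equisingular if and only if they have the same Puiseux exponents.

\subsection{Chains of lattices}
\label{sec: chains}

Let $\Lambda=\bigoplus_bk[[t_b]]^{r_b}$ with $r_b\ge1$, let $V=\bigoplus_bk((t_b))^{r_b}$, and put $t=(t_b)\in\tO$. A \emph{lattice} is a $k$-subspace $L$ with $t^m\Lambda\subset L\subset t^{-m}\Lambda$ for some $m$. Thus lattices are points of ordinary Grassmannians, and we can speak of families and of varieties of lattices. In particular, $\Quot^l_R(\Lambda)$ and $\Std^l_R(\Lambda)$ are defined over $k$ as in the introduction.

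Let $x$ be a topologically nilpotent continuous automorphism of $V$, for example a coordinate. Then $V$ is a vector space of some finite dimension $N$ over $F=k((x))$, and the $x$-stable lattices are the usual $k[[x]]$-lattices.

\begin{definition}
An {\bf $x$-chain} is a sequence of lattices $L=(L_i)_{i\in\Z}$ such that $L_i\supsetneq L_{i+1}$ and $L_{i+p}=xL_i$ for some $p\ge1$, called the period. It is {\bf complete} if $p=N$. The {\bf position} $\pos(L,M)$ of two $x$-chains is the orbit of the pair $(L,M)$ under $\GL_F(V)$.
\end{definition}

The numbering is a part of the data, so a chain has a distinguished member $L_0$. The chains with a given dimension vector $(\dim L_i/L_{i+1})$ form a partial affine flag variety. By convention, the zero space has exactly one chain. We use the following standard facts.

\begin{itemize}
\item[(1)] Any two chains have a common adapted basis. Therefore $\pos(L,M)$ is determined by the numbers
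$$
d_{ij}=\dim L_i/(L_i\cap M_j),
$$
and the set of positions depends only on $N$. Any inclusion or equality between lattices built from the $L_i$ and $M_j$ by sums and intersections depends only on the position. So does the codimension of one such lattice in another.

\item[(2)] For a family of pairs of chains over a variety, the position takes finitely many values. Its level sets form a filtered partition, because the $d_{ij}$ are semicontinuous.

\item[(3)] Suppose that the sum of two families of lattices over a variety has constant index. Then their sum and intersection are again families of lattices, because a map of vector bundles of constant rank on a reduced scheme has kernel and image that are subbundles.
\end{itemize}

All the maps between varieties of chains in Sections \ref{sec: triangles} and \ref{sec: moves} are built from sums and intersections of constant index. By (3) they are morphisms, and we will not repeat this each time.

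\subsection{Triangles of chains}
\label{sec: triangles}

The next statement is a version in families of Deodhar's decomposition \cite{Deodhar}. For fibers of parahoric convolution maps see Haines \cite{Haines}. We give the argument, since we need both the families and the control of types.

\begin{proposition}
\label{prop: triangle}
For any positions $A,B,D$ there is a polynomial $m_{AB}^D\in\Z_{\ge0}[u,v]$, independent of $k$, with the following property. Let $S$ be a variety with a cell decomposition of type $P$, and let $(L_s,M_s)_{s\in S}$ be a family of pairs of chains in position $D$. Then
$$
\{(s,K):\ s\in S,\ \pos(L_s,K)=A,\ \pos(K,M_s)=B\}
$$
has a cell decomposition of type $m_{AB}^DP$.
\end{proposition}

\begin{proof}
We may assume that $S=\Gm^a\times\A^b$. All vector bundles on $S$ are trivial by Swan's extension of the Quillen--Suslin theorem \cite{Swan}.

We first reduce to complete chains. The quotients
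$$
G_{ij}=(L_i\cap M_j)/(L_{i+1}\cap M_j+L_i\cap M_{j+1})
$$
are vector bundles on $S$. They are the graded pieces of the filtration induced by $M$ on $L_i/L_{i+1}$, and also of the filtration induced by $L$ on $M_j/M_{j+1}$. Choose complete flags of subbundles in all $G_{ij}$, compatibly with multiplication by $x$. These refine $L$ and $M$ to families of complete chains $\widehat L$ and $\widehat M$. Their position is constant and depends only on $D$, as one sees in an adapted basis at each point.

Partition our variety by the value $A'$ of $\pos(\widehat L,K)$, which determines $\pos(L,K)$. The lattices $(\widehat L_i\cap K_j)+K_{j+1}$ form a complete chain $\widehat K$ with $\widehat K_0=K_0$, and $\widehat A=\pos(\widehat L,\widehat K)$ depends only on $A'$. The map $K\mapsto\widehat K$ identifies the chains in position $A'$ with $\widehat L$ and the chains in position $\widehat A$ with $\widehat L$. Its inverse forgets the added members. Finally, partition by $\pos(\widehat K,\widehat M)$, which determines $\pos(K,M)$. Each of the resulting pieces is a variety as in the statement, for three complete chains.

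Positions of complete chains form the extended affine symmetric group, and we use induction on the length of $A$. If the length is zero then $K$ is $L$ with shifted numbering. The variety is then $S$ or empty, depending only on $A,B,D$.

Otherwise write $A=s_iA_1$ with $A_1$ shorter. If $\pos(L,K)=A$, there is a unique chain $L'$ with $\pos(L,L')=s_i$ and $\pos(L',K)=A_1$. It is obtained by replacing $L_i$ with the line that $K$ induces in the plane $L_{i-1}/L_{i+1}$. Conversely, these two conditions imply $\pos(L,K)=A$.

The chains $L'$ with $\pos(L,L')=s_i$ form the complement of the section $\sigma_L=L_i/L_{i+1}$ in the $\PP^1$-bundle $\PP(L_{i-1}/L_{i+1})$ over $S$. The chain $M$ induces a second section $\sigma_M$. The position of $(L',M)$ takes one of the values $D,s_iD$ on $\sigma_M$, and the other value away from it. Depending on $D$, the two sections coincide everywhere or nowhere.

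In the first case the $L'$ form $S\times\A^1$, and $\pos(L',M)=s_iD$. In the second case they form a closed copy of $S$ with position $s_iD$, and an open copy of $S\times\Gm$ with position $D$. We apply the induction hypothesis over these cells, and obtain the result with
$$
m_{AB}^D=v\,m_{A_1B}^{s_iD}\qquad\text{or}\qquad m_{AB}^D=m_{A_1B}^{s_iD}+u\,m_{A_1B}^{D},
$$
respectively.
\end{proof}

\begin{corollary}
\label{cor: polygon}
In the same setting, fix positions $B_0,\dots,B_{p-1}$. The variety of all $s\in S$ and sequences of chains $L_s=K^0,K^1,\dots,K^p=M_s$ with $\pos(K^i,K^{i+1})=B_i$ has a cell decomposition of type $mP$, where $m$ depends only on $D$ and the $B_i$.
\end{corollary}

\begin{proof}
For $p=1$ this is clear. For $p>1$, partition by $\pos(K^1,M_s)$, apply Proposition \ref{prop: triangle} to the variety of pairs $(s,K^1)$, and use induction on $p$.
\end{proof}

\section{Moves on chains}
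\label{sec: moves}

Throughout this section $\cS$ denotes a variety of $x$-stable lattices. For $g\in\GL_F(V)$ and a position $A$, put
$$
Y_A(x,g;\cS)=\{x\text{-chains }L:\ L_0\in\cS,\ \pos(L,gL)=A\}.
$$

\begin{definition}
The triple $(x,g,\cS)$ is {\bf cellular} if all varieties $Y_A(x,g;\cS)$ admit cell decompositions. A position $A=\pos(L,M)$ is {\bf strict} if $M_i\subset L_{i+1}$ for all $i$.
\end{definition}

Replacing $g$ by $g^{-1}$ or by $x^jg$ only relabels the varieties $Y_A$, so it does not affect cellularity. If $\cS$ has a filtered partition, it is enough to check cellularity on each piece.

\begin{remark}
\label{rem: universal}
Each statement in this section builds new cell decompositions from given ones. The proofs express the new types as linear combinations of the given types, or of their products, with coefficients in $\Z_{\ge0}[u,v]$. The coefficients and the ranges of summation depend only on the positions and the dimensions involved. They do not depend on $k$, on the operators or on $\cS$. We call this property {\bf universality}.
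\end{remark}

\subsection{Elementary moves}

Let $L$ and $M$ be $x$-chains, where $L$ has period $p$, and let $0\le i<p$. As $j$ runs over $\Z$, the lattices
\begin{equation}
\label{eq: induced}
(M_j\cap L_i)+xL_0
\end{equation}
decrease from $L_i$ to $xL_0$. Let $\pi_i(L,M)$ be the chain which begins with $L_0,\dots,L_i$ and continues down to $xL_0$ through the distinct lattices \eqref{eq: induced}. Its period may differ from $p$.

\begin{definition}
An {\bf elementary move} is one of the maps $L\mapsto\pi_i(L,gL)$ or $L\mapsto\pi_i(L,g^{-1}L)$.
\end{definition}

A move does not change $L_0$. Its key property is the following.

\begin{proposition}
\label{prop: move}
Let $\pi$ be the restriction of an elementary move to $Y_A(x,g;\cS)$. If a subvariety $Z\subset Y_D(x,g;\cS)$ has a cell decomposition of type $P$, then $\pi^{-1}(Z)$ has a cell decomposition of type $mP$, where $m$ depends only on $A$, $D$ and the move.
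\end{proposition}

\begin{proof}
Replacing $g$ by $g^{-1}$ if necessary, we may assume that $\pi(L)=\pi_i(L,gL)$. If $\pos(L,M)=A$ and $L'=\pi_i(L,M)$, then the positions
\begin{equation}
\label{eq: UB}
\pos(L,L')=U,\qquad\pos(L',M)=B
\end{equation}
depend only on $A$ and $i$. We claim that, conversely, \eqref{eq: UB} implies $L'=\pi_i(L,M)$ and $\pos(L,M)=A$.

Indeed, $U$ records that $L_a=L'_a$ for $0\le a\le i$. The position $B$ records that
$$
(M_j\cap L'_i)+xL'_0=L'_{c(j)}
$$
for a certain function $c$, and that all members of $L'$ between $L'_i$ and $xL'_0$ arise in this way. Hence $L'=\pi_i(L,M)$.

It remains to find the numbers $\dim L_a/(L_a\cap M_j)$ for $0\le a<p$. For $a\le i$ they are given by $B$. For $a>i$ we have $xL_0\subset L_a\subset L_i$, so the modular law gives $(L_a\cap M_j)+xL_0=L_a\cap L'_{c(j)}$. Therefore
$$
\dim\frac{L_a}{L_a\cap M_j}=\dim\frac{L_a}{L_a\cap L'_{c(j)}}+\dim\frac{xL'_0}{xL'_0\cap M_j}.
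$$
The first summand is determined by $U$ and the second by $B$. This proves the claim.

By the claim, $L\mapsto(\pi(L),L)$ is an isomorphism from $\pi^{-1}(Z)$ to
$$
\{(L',L):\ L'\in Z,\ \pos(g^{-1}L',L)=B,\ \pos(L,L')=U\}.
$$
The pair $(g^{-1}L',L')$ has position $D$ for all $L'\in Z$. So Proposition \ref{prop: triangle} applies, with $m=m_{BU}^D$.
\end{proof}

By a \emph{procedure} we mean a rule that applies a bounded number of elementary moves to a chain. The choice of the next move, or the decision to stop, may depend only on the positions $\pos(L,gL)$ of the chains obtained so far.

\begin{corollary}
\label{cor: procedure}
For each position $D$, let $Z_D\subset Y_D(x,g;\cS)$ be a subvariety with a cell decomposition. Suppose that some procedure takes every chain with $L_0\in\cS$ into $\bigcup_DZ_D$. Then $(x,g,\cS)$ is cellular.
\end{corollary}

\begin{proof}
Partition $Y_A$ by the sequence $A=A_0,A_1,\dots,A_m$ of positions met during the procedure. This partition is filtered, since each move is a morphism on each $Y_{A_j}$. The sequence determines the moves. The corresponding piece is obtained from $Z_{A_m}$ by taking successive preimages in $Y_{A_{m-1}},\dots,Y_{A_0}$, and we apply Proposition \ref{prop: move} $m$ times.
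\end{proof}

\subsection{Enlarging the lattice}

\begin{lemma}
\label{lem: enlarge}
Let $z\in\GL_F(V)$, let $e\ge0$, and let $\cS^+$ be a variety of $x$-stable lattices. Define
$$
\cS=\{M:\ xM\subset M,\ xzM\subset M,\ \dim(M+zM)/M=e,\ M+zM\in\cS^+\}.
$$
If $(x,z,\cS^+)$ is cellular, then so is $(x,z,\cS)$.
\end{lemma}

\begin{proof}
The set $\cS$ is locally closed, and it is bounded since $x(M+zM)\subset M\subset M+zM$. We use the single move $L\mapsto\pi_0(L,zL)$. For $L_0\in\cS$ the new chain contains $(xzL_0\cap L_0)+xL_0=x(L_0+zL_0)$, and so it contains $L_0+zL_0$.

Let $Z_D\subset Y_D(x,z;\cS)$ consist of the chains that have $L_0+zL_0$ as a member. The conditions
$$
xzL_0\subset L_0,\qquad\dim(L_0+zL_0)/L_0=e,\qquad L_0+zL_0=L_{-j}
$$
depend only on $D$. If they hold for some $j$, then shifting the numbering by $j$ identifies $Z_D$ with $Y_{D'}(x,z;\cS^+)$, where $D'$ is the shifted position. Otherwise $Z_D$ is empty. Now apply Corollary \ref{cor: procedure}.
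\end{proof}

\subsection{Separating the branches}

Divide the branches into two groups, and write $V=V'\oplus V''$ accordingly. Let $\cS'$ and $\cS''$ be varieties of $x$-stable lattices in $V'$ and $V''$. We regard $\cS'\times\cS''$ as the variety of their direct sums.

\begin{lemma}
\label{lem: split}
Suppose that $g\in\GL_F(V)$ preserves $V'$ and $V''$, and that:

a) $g$ is topologically nilpotent on $V'$, we have $gM\subset M$ for all $M\in\cS'$, and $Y_{A'}(x,g;\cS')$ has a cell decomposition for every strict $A'$;

b) we have $gM\supset M$ for all $M\in\cS''$, and $(x,g,\cS'')$ is cellular.

Then $(x,g,\cS'\times\cS'')$ is cellular.
\end{lemma}

\begin{proof}
Let $L'$ and $L''$ be chains in $V'$ and $V''$. Their \emph{concatenation} is the chain
$$
L'_0\oplus L''_0\ \supset\ L'_1\oplus L''_0\ \supset\dots\supset\ xL'_0\oplus L''_0\ \supset\ xL'_0\oplus L''_1\ \supset\dots\supset\ xL'_0\oplus xL''_0.
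$$
Its position with respect to its $g$-translate is determined by $A'=\pos(L',gL')$ and $A''=\pos(L'',gL'')$. Let $Z_D\subset Y_D(x,g;\cS'\times\cS'')$ be the closed subset of concatenations with strict $A'$. It has a filtered partition into products $Y_{A'}(x,g;\cS')\times Y_{A''}(x,g;\cS'')$, so it has a cell decomposition.

Let $N'=\dim_FV'$, and consider the following procedure. For $i=0,1,\dots$, stop if $\dim L_0/L_i\ge N'$, and otherwise replace $L$ by $\pi_i(L,gL)$. We show by induction that at the beginning of step $i$
\begin{equation}
\label{eq: split}
L_a=L'_a\oplus L''_0\quad(0\le a\le i),\qquad gL'_a\subset L'_{a+1}\quad(0\le a<i).
\end{equation}
This is clear for $i=0$. Assume \eqref{eq: split}, and suppose that the procedure does not stop. Then $L'_i$ is $g$-stable and $L'_i\supsetneq xL'_0$. The new chain contains the lattice
$$
(gL_i\cap L_i)+xL_0=(gL'_i+xL'_0)\oplus L''_0.
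$$
This lattice is strictly smaller than $L_i$, because $g$ is nilpotent on $L'_i/xL'_0$. So the new $L_{i+1}$ lies between it and $L_i$, which gives \eqref{eq: split} for $i+1$.

When the procedure stops, we have $L_i=xL'_0\oplus L''_0$. Hence the output is a concatenation with strict $A'$, and Corollary \ref{cor: procedure} applies.
\end{proof}

\subsection{Translating the operator}

In general the position of $(L,gL)$ is not a function of the position of $(L,(g-c)L)$. We first move to chains for which it is.

\begin{lemma}
\label{lem: translate}
Let $g,h\in\GL_F(V)$ be such that $g-h$ is a scalar from $k[[x]]$, and suppose that $gM=M$ for all $M\in\cS$. If $(x,h,\cS)$ is cellular, then so is $(x,g,\cS)$.
\end{lemma}

\begin{proof}
For an $x$-stable lattice $M$ we have $M\cap g^{-1}M=M\cap h^{-1}M$. Denote this lattice by $M^-$. We call $L$ a \emph{Krylov chain} if for each $i$ the lattice $L_i^-$ equals $L_i$ or $L_{i+1}$. Its \emph{shape} consists of the dimension vector and the set $I=\{i:L_i^-=L_i\}$.

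Whether $L$ is a Krylov chain, and its shape, can be read from $\pos(L,gL)$, and also from $\pos(L,hL)$. Therefore the Krylov chains of a given shape with $L_0\in\cS$ form a variety with a filtered partition into varieties $Y_A(x,h;\cS)$. In particular, it has a cell decomposition.

Let $L_0\in\cS$. Since $gL_0=L_0$, the operator $g$ preserves the index of every lattice. So $L_i^-=L_i$ if and only if $g^{-1}L_i=L_i$. For a Krylov chain it follows that $g^{-1}L_j\supset L_{j+1}$ for all $j$, and that
$$
L_i\cap g^{-1}L_j=\begin{cases}
L_i&\text{if }i>j,\\
g^{-1}L_j&\text{if }i\le j\text{ and }[i,j]\cap I\ne\emptyset,\\
L_{j+1}&\text{if }i\le j\text{ and }[i,j]\cap I=\emptyset.
\end{cases}
$$
In the second case we use $g^{-1}L_j\subset g^{-1}L_s=L_s\subset L_i$ for $s\in[i,j]\cap I$. In the third case, for $i\le a\le j$ we have
$$
L_a\cap g^{-1}L_j=L_a^-\cap g^{-1}L_j=L_{a+1}\cap g^{-1}L_j.
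$$
Thus the shape determines $\pos(L,g^{-1}L)$, and hence $\pos(L,gL)$. Let $Z_D$ be the set of Krylov chains in $Y_D(x,g;\cS)$. We have shown that $Z_D$ consists of all Krylov chains of one shape with $L_0\in\cS$ if $D$ is the position attached to that shape, and is empty otherwise. So it has a cell decomposition.

It remains to give a procedure that produces Krylov chains. For $i=1,2,\dots$, as long as $i$ is less than the current period, do nothing if $L_i^-=L_i$, and otherwise replace $L$ by $\pi_i(L,g^{-1}L)$. The Krylov condition holds at the index $0$. Suppose that it holds at $0,\dots,i-1$ and that $L_i^-\ne L_i$. Then $g^{-1}L_j\supset L_i$ for all $j<i$, and $xL_0\subset L_i^-$. Hence the lattice $(g^{-1}L_j\cap L_i)+xL_0$ equals $L_i$ for $j<i$ and equals $L_i^-$ for $j=i$. After the move we therefore have $L_{i+1}=L_i^-$, while $L_0,\dots,L_i$ are unchanged.

The period never exceeds $N$, so the procedure stops at a Krylov chain. Corollary \ref{cor: procedure} completes the proof.
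\end{proof}

\subsection{Exchanging the coordinates}

The last operation relates two different loop groups, since the dimensions of $V$ over $k((x))$ and over $k((y))$ usually differ.

\begin{lemma}
\label{lem: swap}
Let $(x,y)$ be coordinates on a germ with normalization $\tO$, and let $\cS$ be a variety of lattices stable under both. If $(y,x,\cS)$ is cellular, then $Y_A(x,y;\cS)$ has a cell decomposition for every strict $A$.
\end{lemma}

\begin{proof}
Let $L$ be an $x$-chain of period $p$ with $\pos(L,yL)=A$, so that $yL_i\subset L_{i+1}$. For $i\in\Z$, the lattices $L_j+yL_i$ with $j\ge i$ decrease from $L_i$ to $yL_i$. The distinct ones form one period of a $y$-chain $K^i$, and
$$
K^i_0=L_i,\qquad K^i_1=L_{i+1},\qquad K^{i+p}=xK^i.
$$
The numbers $n_{ij}=\dim L_i/(L_j+yL_i)$, $j\ge i$, are determined by $A$. They also determine $A$, since for $j<i$ we simply have $L_j\supset yL_i$.

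We claim that $B_i=\pos(K^i,K^{i+1})$ depends only on $A$ and $i$. Both chains contain $L_{i+1}$, so it is enough to compare their members between $L_{i+1}$ and $yL_{i+1}$. For $K^i$ these are $yL_{i+1}$ and the lattices $L_j+yL_i$ with $j>i$. For $K^{i+1}$ these are the lattices $L_{j'}+yL_{i+1}$ with $j'>i$. We have
$$
(L_j+yL_i)+(L_{j'}+yL_{i+1})=L_{\min(j,j')}+yL_i,
$$
so all the required dimensions are expressed through the $n_{ij}$. This proves the claim. We also see that
\begin{equation}
\label{eq: swap}
K^{i+1}_0=K^i_1,\qquad K^{i+1}_a+yK^i_0=K^i_{\varphi_i(a)}\quad(a\ge0),
\end{equation}
where the functions $\varphi_i$ depend only on $A$.

The positions $B_i$ are defined even if no chain $L$ as above exists. Indeed, if the two dimension vectors in $A$ differ, then $Y_A$ is empty. Otherwise $A=\pos(L,y_1L)$ for some chain $L$ and some $y_1\in\GL_F(V)$. This $y_1$ is topologically nilpotent, and we use the \emph{model} $(L,y_1)$ to define $B_i$ and $\varphi_i$. If $V$ has different dimensions over $k((y_1))$ and $k((y))$, then again $Y_A$ is empty. We exclude these two cases.

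Now let $(K^i)_{i\in\Z}$ be any $y$-chains with $\pos(K^i,K^{i+1})=B_i$ and $K^{i+p}=xK^i$. The relations \eqref{eq: swap} depend only on $B_i$, so they hold for these chains. Put $L_i=K^i_0$. By the first relation, $L$ is an $x$-chain with $yL_i\subset L_{i+1}$. By the second relation and induction on $j-i$,
$$
L_j+yL_i=(L_j+yL_{i+1})+yL_i=K^i_{\varphi_i\varphi_{i+1}\cdots\varphi_{j-1}(0)}\qquad(j>i).
$$
The index on the right is the same as in the model. So the lattices $L_j+yL_i$ exhaust one period of $K^i$, and their codimensions in $L_i$ are the $n_{ij}$. Hence $\pos(L,yL)=A$, and the $K^i$ are exactly the chains constructed from $L$.

We have obtained an isomorphism
$$
Y_A(x,y;\cS)\simeq\{(K^0,\dots,K^p):\ K^0_0\in\cS,\ K^p=xK^0,\ \pos(K^i,K^{i+1})=B_i\}.
$$
Partition the right hand side by $D=\pos(K^0,xK^0)$, and apply Corollary \ref{cor: polygon} with $S=Y_D(y,x;\cS)$.
\end{proof}

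\begin{remark}
For complete chains, $A$ is an affine permutation. It can be drawn as a curve on a torus, as in \cite{GL}, and the lemma slices this picture in the other direction. The passage from $A$ to $(B_i)$ is then the encoding of a juggling pattern by cards from \cite{ER}.
\end{remark}

\section{Induction on blow-ups}
\label{sec: induction}

\subsection{Standard modules}

The following is the main technical result of the paper. The coordinates are not assumed to be transversal, since this property is lost under blow-ups.

\begin{theorem}
\label{thm: std}
Let $R$ be a germ with coordinates $(x,y)$. Then $(x,y,\Std^l_R(\Lambda))$ is cellular for all $\Lambda$ and $l$. The decomposition of $Y_A(x,y;\Std^l_R(\Lambda))$ can be chosen so that its type depends only on $A$, $l$, the equisingularity type of $R$, and the numbers $r_b$, $\Ord_bx$, $\Ord_by$.
\end{theorem}

\begin{proof}
We use induction on the pair $(\delta(R),\sum_b\Ord_bx)$, ordered lexicographically.

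Suppose first that $\sum_b\Ord_bx=1$. Then $R=\tO=k[[x]]$, the only standard module is $\Lambda$, and $y$ is a unit times a power of $x$. So each $Y_A$ is empty or is a partial flag variety of $\Lambda/x\Lambda$, and we take its Schubert cells.

In all other cases we use the notation of Section \ref{sec: curves}, with $z=y/x$. We give the germs $R_c$ the following coordinates:
\begin{equation}
\label{eq: new coordinates}
(x,\ z)\ \text{ for }c=0,\qquad(z^{-1},\ y)\ \text{ for }c=\infty,\qquad(x,\ z-c-\lambda_cx)\ \text{ for }c\in k^*.
\end{equation}
Here $\lambda_c\in k$ is chosen so that $z-c-\lambda_cx$ is transversal in $R_c$. This is possible since each branch excludes at most one value.

The induction hypothesis applies to all these germs. If $R$ is singular, this follows from Lemma \ref{lem: blowup}. If $R$ is smooth and $\Ord\,x>1$, then $\Ord\,y=1$, only $c=\infty$ occurs, and $\Ord\,z^{-1}=\Ord\,x-1$.

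Since $y=xz$, we need to prove that $(x,z,\Std^l_R(\Lambda))$ is cellular.

\smallskip
{\bf Step 1: passing to the blow-up.} For an $R$-stable lattice $M$ put $M^{(0)}=M$ and
$$
M^{(i)}=M^{(i-1)}+zM^{(i-1)}=x^{-i}\fm^iM.
$$
All these lattices are $R$-stable, and $M^{(n)}$ is $R'$-stable by Lemma \ref{lem: blowup}. The numbers $e_i=\dim M^{(i)}/M^{(i-1)}$, $1\le i\le n$, define a filtered partition of $\Std^l_R(\Lambda)$. Fix one piece of it.

The fractional ideal $\fa=\tO+z\tO$ is invertible. Put
$$
\Lambda'=\fa^n\Lambda,\qquad l'=l+\dim\Lambda'/\Lambda-\sum_ie_i.
$$
We have $\tO M^{(n)}=\fa^n\,\tO M$, so $\tO M=\Lambda$ if and only if $\tO M^{(n)}=\Lambda'$. Let $\cS^{(n)}$ be the variety of $R'$-submodules of $\Lambda'$ of colength $l'$ that generate $\Lambda'$ over $\tO$. For $i=n,\dots,1$, define $\cS^{(i-1)}$ from $\cS^{(i)}$ and $e_i$ as in Lemma \ref{lem: enlarge}. Then $\cS^{(0)}$ is exactly our piece. By Lemma \ref{lem: enlarge}, applied $n$ times, it is enough to prove that $(x,z,\cS^{(n)})$ is cellular.

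Write $V=\bigoplus_cV_c$ and $\Lambda'=\bigoplus_c\Lambda'_c$. Every $R'$-module is a direct sum of $R_c$-modules. So $\cS^{(n)}$ is a disjoint union of the open and closed subsets
$$
\prod_c\cS_c,\qquad\cS_c=\Std^{l_c}_{R_c}(\Lambda'_c),\qquad\sum_cl_c=l'.
$$
Fix one of them. For a set $T$ of values of $c$, write $V_T=\bigoplus_{c\in T}V_c$ and $\cS_T=\prod_{c\in T}\cS_c$.

\smallskip
{\bf Step 2: the points $c\ne0,\infty$.} We claim that for $T\subset k^*$ and for every $\phi\in k[[x]]$ with $\phi(0)\notin T$, the triple $(x,z-\phi,\cS_T)$ is cellular.

We use induction on $|T|$, the empty set being trivial. Pick $c\in T$ and put $h=z-c-\lambda_cx$. On $V_c$ the operator $h$ is topologically nilpotent, and $(x,h,\cS_c)$ is cellular by the main induction hypothesis. For $c'\in T\setminus\{c\}$ the element $h$ is a unit of $R_{c'}$, and $(x,h,\cS_{T\setminus\{c\}})$ is cellular by the induction on $|T|$. By Lemma \ref{lem: split}, the triple $(x,h,\cS_T)$ is cellular.

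The element $g=z-\phi$ is a unit of $R_{c'}$ for all $c'\in T$, so it fixes every lattice in $\cS_T$. Since $g-h\in k[[x]]$, the claim follows from Lemma \ref{lem: translate}.

From now on $T$ is the set of all values $c\ne0,\infty$. Taking $\phi=0$, we conclude that $(x,z,\cS_T)$ is cellular.

\smallskip
{\bf Step 3: the points $0$ and $\infty$.} If one of these values does not occur, we skip the corresponding paragraph.

On $V_0$ the operator $z$ is topologically nilpotent, and $(x,z,\cS_0)$ is cellular by the induction hypothesis. We apply Lemma \ref{lem: split} with $g=z$, $V'=V_0$ and $V''=V_T$, and find that $(x,z,\cS_0\times\cS_T)$ is cellular.

The triple $(z^{-1},y,\cS_\infty)$ is cellular by the induction hypothesis. Since $x=z^{-1}y$, so is $(z^{-1},x,\cS_\infty)$. The elements $x$ and $z^{-1}$ are coordinates on the germ $k[[x]][z^{-1}]\subset R_\infty$, which has the same normalization. By Lemma \ref{lem: swap}, the variety $Y_A(x,z^{-1};\cS_\infty)$ has a cell decomposition for every strict $A$. Every lattice $M\in\cS_0\times\cS_T$ satisfies $z^{-1}M\supset M$. So Lemma \ref{lem: split} applies with $g=z^{-1}$, $V'=V_\infty$ and $V''=V_0\oplus V_T$.

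We conclude that $(x,z,\prod_c\cS_c)$ is cellular, as required.

\smallskip
{\bf Step 4: the types.} By Remark \ref{rem: universal}, the types are computed from the types for the germs $R_c$ by formulas that involve only positions, the colengths, the multiplicity $n$, the number $\dim\Lambda'/\Lambda$ and the dimensions of the spaces $V_c$. The last three are determined by the numbers $r_b$, $\Ord_bx$ and $\Ord_by$. These numbers also tell which branches have $c=0$ and $c=\infty$.

The equisingularity type of $R$ determines the grouping of the remaining branches and the equisingularity types of all $R_c$. Finally, the orders of the coordinates \eqref{eq: new coordinates} are determined by the same data, because $\Ord_b(z-c-\lambda_cx)$ is the multiplicity of $b$ in $R_c$. For two germs with the same data we process the points of $T$ in corresponding orders, and by induction we obtain the same types.
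\end{proof}

\begin{example}
Let $(x,y)=(t^2,t^3)$ and $\Lambda=\tO$, so that $z=t$. A standard module $M\ne\tO$ has colength $1$, and $M+zM=\tO$. The first use of Lemma \ref{lem: enlarge} turns $M$ into the chain $\tO\supset M\supset x\tO$. The next move replaces $M$ by $t\tO$. Its fiber is the line $\PP(\tO/x\tO)$ without the point $t\tO$, so $\Std^1_R(\tO)$ is a cell of type $v$.
\end{example}

\begin{example}
\label{ex: node}
Consider the complex node with $x=(t_1,t_2)$ and $y=(t_1,-t_2)$, so that $z=(1,-1)$. A standard module $M\ne\tO$ again gives a chain $\tO\supset M\supset x\tO$. Now $M$ can be any line in $\tO/x\tO=\C^2$ except the two axes. The move from Lemma \ref{lem: split} sends all these lines to one axis, and its fiber $\Std^1_R(\tO)\simeq\Gm$ is a cell of type $u$.
\end{example}

\subsection{Quot schemes}

\begin{proposition}
\label{prop: quot}
Theorem \ref{thm: std} remains true with $\Quot^l_R(\Lambda)$ in place of $\Std^l_R(\Lambda)$.
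\end{proposition}

\begin{proof}
Partition $Y_A(x,y;\Quot^l_R(\Lambda))$ by the colength $l_1$ of $\tO L_0$ in $\Lambda$. This partition is filtered, and on each piece $L\mapsto\tO L_0$ is a morphism to the variety of $\tO$-submodules of $\Lambda$ of colength $l_1$.

The latter variety is paved by the cells of Hermite normal form, which depend only on $l_1$ and the ranks. Such a cell $H$ is an affine space that parametrizes tuples $\eta$ of triangular matrices over the rings $k[t_b]$, with fixed powers of $t_b$ on the diagonals. The tuple $\eta$ corresponds to the submodule $\eta\Lambda$. The operator $\eta$ commutes with $x$ and $y$, and its inverse depends algebraically on the point of $H$. Therefore $(\eta,L)\mapsto\eta L$ is an isomorphism from $H\times Y_A(x,y;\Std^{l-l_1}_R(\Lambda))$ to the preimage of $H$.
\end{proof}

\subsection{Proof of Theorem \ref{thm: intro quot}}

Choose coordinates with both $x$ and $y$ transversal, so that their orders are determined by the equisingularity type. Let $\cS$ be $\Std^l_R(\Lambda)$ or $\Quot^l_R(\Lambda)$.

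A point of $\cS$ is the same as an $x$-chain of period $1$ with $L_0\in\cS$. So $\cS$ has a filtered partition into varieties $Y_A(x,y;\cS)$, and $\rho=\dim L_0/(xL_0+yL_0)$ is determined by $A$. Parts (a) and (b) now follow from Theorem \ref{thm: std} and Proposition \ref{prop: quot}.

The flags in part (c) are the $x$-chains with $yL_i\subset L_i$ for all $i$. The pairs with $L'\neq L$ are the $x$-chains of period at most $2$ with $L_0=L$, $L_1=L'$ and $yL_0\subset L_1$. Both conditions depend only on $\pos(L,yL)$, so the same argument applies. \qed

\section{Compactified Jacobians and affine Springer fibers}
\label{sec: applications}

\subsection{Nested Dyck paths}
\label{sec: dyck}

Let $R\subset k[[t]]$ be the ring of a branch $C$. As in \cite{GMO}, the compactified Jacobian $\overline{JC}$ is the variety of $R$-stable lattices in $k((t))$ of the same index as $R$. If such a lattice contains an element $f$, then it contains $fR$, and comparing indices gives $\Ord\,f\ge0$. Hence
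\begin{equation}
\label{eq: JC}
\overline{JC}=\Quot_R^{\delta}(k[[t]]).
\end{equation}

Let $(\beta_0;\beta_1,\dots,\beta_\ell)$ be the Puiseux exponents of a complex branch. Its Newton pairs $(p_i,s_i)$ are the pairs of coprime positive integers defined by
$$
\frac{\beta_i}{\beta_0}=\frac{s_1}{p_1}+\frac{s_2}{p_1p_2}+\dots+\frac{s_i}{p_1\cdots p_i}.
$$
An $(a,b)$ Dyck path is a lattice path with $a$ vertical and $b$ horizontal steps that stays weakly on a fixed side of the diagonal. Its area is the number of full boxes between the path and the diagonal.

\begin{definition}[\cite{KivTsai}]
A {\bf nested Dyck path} $\Pi$ consists of Dyck paths of levels $\ell,\ell-1,\dots,1$. There is one path of level $\ell$, and it is a $(p_\ell,s_\ell)$ Dyck path. To each vertical run of length $d$ in a path of level $i+1$ there is attached a $(dp_i,ds_i)$ Dyck path of level $i$. The sum of the areas of all these paths is denoted by $\area(\Pi)$.
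\end{definition}

\begin{theorem}[\cite{KivTsai}]
\label{thm: KT}
Let $q$ be a power of a prime not dividing $\beta_0$. For the branch $(t^{\beta_0},t^{\beta_1}+\dots+t^{\beta_\ell})$ over $\mathbb{F}_q$ one has
$$
|\overline{JC}(\mathbb{F}_q)|=\sum_{\Pi}q^{\delta-\area(\Pi)}.
$$
\end{theorem}

This is the spherical case of the formula for the orbital integrals of tamely ramified inertially elliptic elements in \cite[Section 1.1]{KivTsai}.

\subsection{Proof of Theorem \ref{thm: intro main}}

Parts (a) and (b) follow from \eqref{eq: JC} and Theorem \ref{thm: intro quot}. Let $P(u,v)$ be the type of the decomposition.

Consider the branch $(t^{\beta_0},t^{\beta_1}+\dots+t^{\beta_\ell})$ over $\Q$. It is equisingular to $C$. Its multiplicity sequence is found by a finite computation, which stays valid modulo all but finitely many primes. So for infinitely many $q$ its reduction over $\mathbb{F}_q$ is equisingular to $C$. By Proposition \ref{prop: quot}, applied in transversal coordinates, the compactified Jacobian of the reduction has a cell decomposition of the same type $P$. Counting points and using Theorem \ref{thm: KT}, we obtain the identity of polynomials
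$$
P(q-1,q)=\sum_{\Pi}q^{\delta-\area(\Pi)}.
$$
At $q=1$ the left hand side is the number of cells with $a=0$, which proves the first claim of (c). The second claim follows from Lemma \ref{lem: piecewise}. \qed

\begin{example}
The branch $(t^4,t^6+t^9)$ has $\delta=9$ and Newton pairs $(2,3),(2,3)$. One $(2,3)$ Dyck path has area $1$ and a single vertical run, which carries any of the $23$ Dyck paths in the $4\times6$ rectangle. The other has area $0$ and two runs, which carry $2\cdot2$ pairs of $(2,3)$ Dyck paths. So $\overline{JC}$ is piecewise isomorphic to a disjoint union of $27$ affine spaces. Equivalently, it is piecewise isomorphic to the disjoint union of the compactified Jacobian of the generic curve $(t^4,t^6+t^7)$ and of $\A^7\times\PP^1\times\PP^1$.
\end{example}

\subsection{Proof of Theorem \ref{thm: intro springer}}

We identify $\GL_N(F)/P$ with the set of $x$-chains in $V=F^N$ with a fixed dimension vector. An affine Lusztig variety is given by one value of $\pos(L,\gamma L)$. An affine Springer fiber is given by the conditions $\gamma L_i\subset L_i$. These do not change if we add a complex number to $\gamma$, so we may assume that $\gamma$ is invertible. Then the fiber is given by finitely many values of $\pos(L,\gamma L)$.

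In both cases, choose $m$ so large that $y=x^m\gamma$ is topologically nilpotent and $yL_0\subset L_0$ for all $L\in X$. Since $\gamma$ is semisimple, $R=\C[[x]][y]$ is a germ with coordinates $(x,y)$. The space $V$ is a faithful module over $F[\gamma]$, so it has the form considered in Section \ref{sec: chains}. Put
$$
X_j=\{L\in X:\ L_0\subset x^{-j}\Lambda,\ \dim x^{-j}\Lambda/L_0\le2jN\}.
$$
These closed subvarieties increase with $j$ and exhaust $X$. Each $X_j$ has a filtered partition into varieties $Y_A(x,y;\Quot^l_R(x^{-j}\Lambda))$. So part (a) follows from Proposition \ref{prop: quot}.

If $\gamma$ is regular, then all $r_b=1$ and the $\tO$-lattices form a discrete set. On an irreducible component of $X$ the lattice $\tO L_0$ is then generically constant, so the component lies in some $X_j$. Hence it is the closure of a cell, which proves (b). \qed

\subsection{Proof of Corollary \ref{cor: intro chow}}

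A cell is open in an affine space, so its Chow group is generated by the fundamental class. The first claim follows from the localization sequence. A variety with a cell decomposition is linear in the sense of Totaro. For every complex linear variety the cycle map $\mathrm{CH}_i\otimes\Q\to W_{-2i}H^{BM}_{2i}$ is an isomorphism by \cite[Theorem 3]{Totaro}. \qed

\end{document}
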